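\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lin}{\operatorname{in}}
\newcommand{\lout}{\operatorname{out}}

\title{An $O(nk^{4/3+\eps})$ Bound for the $k$-Level\\ in Arrangements of Pseudoplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bounding the number of vertices on the $k$-level of an arrangement is the dual form of the $k$-set problem. For $n$ pseudoplanes in $\mathbb{R}^3$, Sharir and Ziv obtained the bound $O(nk^{5/3})$, assuming that the intersection curves project to a family of pseudolines.

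We prove the bound $O(nk^{4/3+\eps})$, for every $\eps>0$, without this assumption. It holds in every acyclic uniform oriented matroid of rank four. Apart from the $\eps$, it is the three-dimensional counterpart of Dey's planar bound: the exponent $4/3$ cannot be lowered without lowering the exponent in Dey's bound for pseudolines. The proof follows an extremal arrangement through many scales. It uses a Lov\'asz Lemma for pseudoplanes that do not meet inside a cell, the dual Crossing Lemma, and a positive-fraction Erd\H{o}s--Szekeres theorem.
\end{abstract}

\section{Introduction}

A set $\Lambda$ of $n$ surfaces in $\mathbb{R}^3$ is a \emph{family of pseudoplanes} if
\begin{enumerate}
\item[(i)] each surface is the graph of a continuous function on $\mathbb{R}^2$;
\item[(ii)] any two surfaces meet in a connected bi-infinite $x$-monotone curve;
\item[(iii)] any three surfaces have exactly one common point.
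\end{enumerate}
We assume general position: no four surfaces share a point, and all intersections are crossings. The \emph{level} $\lambda(X)$ of a point $X$ is the number of surfaces strictly below it. We wish to bound the number of vertices of the arrangement $\A(\Lambda)$ at level $k$, which we call the complexity of the $k$-level.

For planes this is dual to counting the $k$-sets of a point set in space. The first subcubic bound is due to B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL}. It was followed by the bounds $O(n^{8/3})$ of Dey and Edelsbrunner~\cite{DE}, $O(nk^{5/3})$ of Agarwal et al.~\cite{AACS}, and $O(nk^{3/2})$ of Sharir, Smorodinsky and Tardos~\cite{SST}. Recently Cao, Qi and Wang~\cite{CQW} obtained $O(nk^{3/2-\eps_0})$ for some $\eps_0>0$, by an argument that uses the linear equations of the planes. T\'oth~\cite{Toth} gave the lower bound $nk\,e^{\Omega(\sqrt{\log k})}$.

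In two dimensions, Dey~\cite{Dey} proved the bound $O(nk^{1/3})$ for lines, and Tamaki and Tokuyama~\cite{TT} extended it to pseudolines. For lines, a power saving~\cite{OAI} and then a near-linear bound~\cite{Gu} were announced in 2026. A near-linear bound is impossible for pseudolines, since Holmsen and Lee~\cite{HL} constructed levels with $\Omega(n^{1.2702})$ vertices.

Less is known about pseudoplanes. Chan~\cite{Chan12} proved the bound $O(n^{2.997})$ for a larger class of surfaces. Sharir and Ziv~\cite{SZ} proved the bound $O(nk^{5/3})$ under a further condition:
\begin{enumerate}
\item[(iv)] the $xy$-projections of the $\binom n2$ intersection curves form a family of pseudolines.
\end{enumerate}
They asked whether $O(nk^{3/2})$ can be reached, and whether (iv) can be relaxed.

We answer both questions. Theorem~\ref{thm:main} states that, under (i)--(iii) alone, the complexity of the $k$-level is
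\[
O\bigl(nk^{4/3+\eps}\bigr)\qquad\text{for every }\eps>0 .
\]
This is also smaller than the bounds of \cite{SST,CQW} for planes. The exponent is as small as it can be without progress on pseudolines: by Proposition~\ref{prop:lower}, a bound $O(n^{a})$ for pseudoplanes, even under (iv), implies the bound $O(n^{a-1})$ for pseudolines.

Here is an outline of the proof. Suppose that the true exponent of the problem is $\beta>7/3$, and refine an extremal arrangement by denser and denser random samples. A refinement by a factor $r$ multiplies the number of cells along the level by about $r^\beta$. In each cell we maintain a partition of the relevant pseudoplanes into classes, and we distinguish two cases.

If few pairs in a class meet inside the cell, a Lov\'asz Lemma shows that the class matters in only about $r^2$ subcells. As we keep refining, the proportion of pairs that meet grows, but by at most $r^{1/3}$ per step. Meanwhile the proportion of \emph{triples} that meet decreases, because three pseudoplanes have only one common point and $\beta>7/3$.

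If many pairs but few triples meet, the class resembles a planar arrangement. We can then split it into about $j$ classes, in each of which only a $1/j$ fraction of the pairs meet.

By alternating these operations we keep the growth of the number of classes near $r^2\cdot r^{1/3}$ per step. Eventually there are fewer classes than cells, which is absurd.

Section~\ref{sec:prelim} fixes the setting and collects general tools. Section~\ref{sec:tools} contains our versions of the Lov\'asz Lemma and of Dey's argument. The upper bound is proved in Section~\ref{sec:upper}, and the lower bound in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Arrangements on the sphere}

We use standard facts about oriented matroids, for which we refer to~\cite{OM}. Give a point the sign $+$, $0$ or $-$ at a surface according as it lies above, on or below that surface.

Let $n\ge4$, and adjoin an element $\infty$ to $\Lambda$. Take the sign vectors of the vertices, with $+$ at $\infty$, together with their negatives. Take also the sign vectors of the ends of the intersection curves, with $0$ at $\infty$. Every triple of elements is then the zero set of exactly two opposite vectors. The vectors that vanish on a given pair form an oriented matroid of rank two. For a pair $\{a,b\}$ this is seen by walking along $a\cap b$, and for a pair $\{a,\infty\}$ by walking around the ends of the pseudolines on $a$. By the modular elimination axiom \cite[Section~3.6]{OM}, our vectors are the cocircuits of a uniform oriented matroid of rank four.

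We delete $\infty$ and apply the Topological Representation Theorem \cite[Chapter~5]{OM}. This gives a simple arrangement of $n$ oriented pseudospheres in $S^3$, in which every original vertex reappears with its level. The arrangement is \emph{acyclic}: some point is below all the pseudospheres (look next to a vertex of the lower envelope), and its antipode is above all of them.

Until the end of Section~\ref{sec:upper}, $\Lambda$ denotes an arbitrary simple acyclic arrangement in $S^3$. For brevity we call its members \emph{planes}, and their pairwise intersections \emph{lines}. A \emph{polytope} is a closed cell of the arrangement of some four or more planes. It is a ball, and its boundary is a cubic planar map. A plane \emph{cuts} a polytope $P$ if it meets its interior; it then separates two vertices of $P$, and meets $P$ in a \emph{polygon}. We will use the following facts.
\begin{itemize}
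\item \emph{Elimination.} If a plane $b$ strictly separates $X$ from $Y$, then there is a point $Z\in b$ with the following property. At every plane that does not strictly separate $X$ from $Y$, the sign of $Z$ is that of $X$ if this is nonzero, and that of $Y$ otherwise.
\item \emph{Circuits.} Any five planes carry a vector in $\{+,-\}^5$, unique up to negation, whose entrywise product with the signs of any point contains both a $+$ and a $-$. Hence the sign vectors have VC-dimension at most $4$. By acyclicity no circuit is constant.
\item \emph{Drawings.} A polygon $Q$ on a plane $b$ can be drawn as a bounded region of $\mathbb{R}^2$ so that the traces on $b$ of the other planes become $x$-monotone pseudolines.
\end{itemize}

Let $\dist(X,Y)$ be the number of planes at which the signs of $X$ and $Y$ differ, so that $|\lambda(X)-\lambda(Y)|\le\dist(X,Y)$. Balls always refer to this distance. By elimination, a plane that misses a ball has the whole ball on one side.

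A \emph{sample at scale $w$} contains each plane independently with probability $1/w$. Put $\overline w=c_0w\log n$, with a large absolute constant $c_0$. A union bound over the $O(n^6)$ pairs of faces shows that, with probability at least $1-1/n$,
\begin{equation}\label{eq:net}
\dist(X,Y)\le \overline w\quad\text{whenever no sampled plane strictly separates $X$ from $Y$.}
\end{equation}

\subsection{Covers, zones and monotone partitions}

We cannot cut a polytope into simplices by new planes, so we use a cover instead. For a finite set $\sigma$ of points, let $\Delta_\sigma$ be the intersection of all open halfspaces of $\Lambda$ that contain $\sigma$. Let $A_\sigma$ be the set of planes that do not have $\sigma$ strictly on one side. Only planes of $A_\sigma$ can meet $\Delta_\sigma$.

\begin{lemma}\label{lem:cover}
Let $P$ be a polytope with $f$ vertices, and let $o\in P$ lie on no plane. Then $P$ is covered by $O(f)$ regions $\Delta_\sigma$, where each $\sigma$ consists of $o$ and three vertices of $P$, and each vertex is used $O(1)$ times. Moreover, $|A_\sigma|\le\sum_{v\in\sigma}\dist(o,v)$.
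\end{lemma}

\begin{proof}
This is the usual Knaster--Kuratowski--Mazurkiewicz argument. Triangulate each facet with $O(1)$ triangles at each vertex, and take the topological cone with apex $o$. For a simplex with vertex set $\sigma$, let $F_\sigma$ be the smallest face of $P$ containing it. The sets $\Delta_\sigma\cap F_\sigma$ increase with $\sigma$. Each lies between an open face of a subarrangement and its closure, and so is contractible. By induction on the skeleta there is thus a continuous map $P\to P$ that sends each simplex into its set $\Delta_\sigma\cap F_\sigma$. This map sends every face of $P$ into itself. It therefore has degree one on the boundary, and is onto. The last assertion is immediate.
\end{proof}

The next lemma is the zone theorem of Aronov, Pellegrini and Sharir~\cite{APS}. We repeat their induction in our setting.

\begin{lemma}\label{lem:zone}
Let $P$ be a polytope, and let $H$ be a set of $m\ge4$ planes, none of which supports a facet of $P$. The open cells of $\A(H)$ that meet $\partial P$ have $O(m^2\log m)$ vertices in total.
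\end{lemma}

\begin{proof}
Call these cells \emph{active}. Call a facet or an edge of $\A(H)$ \emph{popular} if all cells incident to it are active. The planes meet the sphere $\partial P$ in closed curves, any two of which cross at most twice. Hence there are $O(m^2)$ active cells.

A set $Y$ of sign vectors of VC-dimension at most $4$ contains at most $4|Y|$ pairs that differ in a single coordinate~\cite{HLW}. Apply this to the active cells, and then to the popular facets on each plane. It follows that there are $O(m^2)$ popular edges.

Let $z(H)$ count the incidences between facets and active cells, and let $y(H)$ count those between edges and popular facets. Deleting $a\in H$ maps each incidence whose smaller face is not on $a$ to an incidence of the same kind in $\A(H\setminus\{a\})$. Two incidences counted by $z$ merge only along an edge of a popular facet on $a$. Two incidences counted by $y$ merge only at an endpoint of a popular edge on $a$. Hence
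\[
(m-2)y(H)\le\sum_{a}y(H\setminus\{a\})+O(m^2),\qquad
(m-1)z(H)\le\sum_a z(H\setminus\{a\})+y(H).
\]
So the maximum of $y(H)/(m(m-1))$ grows by $O(1/m)$ from $m-1$ to $m$, and then the maximum of $z(H)/m$ grows by $O(\log m)$. Thus $z(H)=O(m^2\log m)$, and Euler's formula finishes the proof.
\end{proof}

Given two linear orders on a set, call a pair \emph{inverted} if the orders disagree on it.

\begin{lemma}\label{lem:ES}
Let $s,j\ge1$. A set of at most $s$ elements with two linear orders can be partitioned into $O(j)$ parts of two kinds. In an \emph{increasing} part, each element is inverted with at most $s/j^2$ others. In a \emph{decreasing} part, each element is non-inverted with at most $s/j^2$ others.
\end{lemma}

\begin{proof}
Suk and Zeng \cite[Theorem~1.1]{SukZeng} proved that among any $m>(t-1)^2$ elements there are $t$ disjoint blocks, each of size $\Omega(m/t^2)$, such that either all or none of the pairs from different blocks are inverted.

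Put $d=\max\{1,\lfloor s/j^2\rfloor\}$. While $m>d$ elements remain, apply this with $t=\lceil\sqrt{m/d}\,\rceil$, trim the blocks to size at most $d$, and remove their union as one part. It has $\Omega(\sqrt{md})$ elements, so $\sqrt m$ decreases by $\Omega(\sqrt d)$. The last $m\le d$ elements form one more part. There are $O(\sqrt{s/d})=O(j)$ parts, and each element has at most $d-1\le s/j^2$ exceptions.
\end{proof}

\section{Two geometric tools}\label{sec:tools}

\subsection{A Lov\'asz Lemma for stacks of pseudoplanes}

One dual form of the Lov\'asz Lemma says that a linear function has $O(n^2)$ local minima at any one level. We need a version inside a polytope, in which the level sets of the function are replaced by planes that merely do not meet there.

\begin{definition}
A \emph{stack} in a polytope $P$ is a sequence $b_1,\dots,b_m$ of planes that cut $P$, such that no point of $P$ is both on or below $b_i$ and on or above $b_{i+1}$. A \emph{pit} under a plane $b$ is a polytope that has a facet on $b$, lies below $b$, and lies above the planes of all its other facets. A \emph{hill} is defined by exchanging above and below.
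\end{definition}

\begin{lemma}\label{lem:lovasz}
Let $b_1,\dots,b_m$ be a stack in a polytope $P$ that has $f$ vertices and is cut by at most $W$ planes. There is a set $M$ of vertices in $P$, none on a plane of the stack, with the following properties.
\begin{enumerate}
\item[(a)] Let $C\subset\operatorname{int}P$ be a pit under some $b_i$, which misses $b_1$ and has no other facet on a plane of the stack. Then $C$ has a vertex in $M$.
\item[(b)] Any $u$ consecutive levels contain $O(fW^2(u+m))$ vertices of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We adapt the sampling identity behind Clarkson's bound on local minima~\cite{Cl}; see also~\cite{Welzl}. Let $A$ be the set of planes that cut $P$ and are not in the stack. Reorient the facet planes of $P$ so that $P$ is on their positive side.

Consider a vertex $v\in P$ whose three planes $a_1,a_2,a_3$ are facet planes or belong to $A$, and which lies above $b=b_i$ and below $b'=b_{i+1}$. Call $v$ \emph{low} if the circuit on $(a_1,a_2,a_3,b,b')$ is $(+,+,+,-,-)$, and \emph{high} if it is $(+,+,+,+,+)$. For $S\subseteq A$, let $\Pi=\Pi_S$ be the part of $P$ on or above all the planes of $S$.

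Suppose that $\Pi$ meets the open slab between $b$ and $b'$. We claim that $\Pi$ has no low vertex in this slab if it meets $b$, and exactly one otherwise.

A point of $\Pi\cap b$ is below $b'$. Its product with the circuit of a low vertex of $\Pi$ would contain no $-$. This proves the first assertion.

Suppose next that $\Pi$ misses $b$, so that it lies above $b$. We use the duality theorem of oriented matroid programming \cite[Section~10.1]{OM}. For oriented planes $g,g'$ not among those defining $\Pi$, it says the following. If $\Pi$ has a point with $g'>0$ and no point with $g'=0$, $g>0$, then $\Pi$ has a vertex with $g'>0$ such that the circuit on its three planes, $g$ and $g'$ is positive at the first four. Apply this with $g=-b$ and $g'=-b'$. The resulting vertex lies above $b$ and below $b'$, which forces the circuit to have equal signs at $b$ and $b'$. So this vertex is low.

If $v\ne v'$ were two low vertices of $\Pi$ in the slab, eliminate $b'$ between $v$ and the antipode of $v'$, obtaining $Z\in b'$. The signs of $Z$ at the planes of $v$ are nonpositive and not all zero, so the circuit of $v$ puts $Z$ below $b$. Its signs at the planes of $v'$ are nonnegative and not all zero, so the circuit of $v'$ puts $Z$ above $b$. This contradiction proves the claim.

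Replacing $(b,b')$ by $(-b',-b)$ gives the same claim for high vertices and $b'$. Let $\chi(v)$ be $1$ for low vertices, $-1$ for high vertices, and $0$ otherwise. Summing over the slabs, we obtain
\begin{equation}\label{eq:tele}
\sum_{v\text{ a vertex of }\Pi,\ v\text{ below }b_i}\chi(v)
=\mathbf 1[\Pi\cap b_i\neq\emptyset]-\mathbf 1[\Pi\cap b_1\neq\emptyset].
\end{equation}
Let $M$ consist of the low vertices with all three planes in $A$. For (a), let $S$ be the set of planes of the other facets of $C$. The part of $\Pi_S$ on or below $b_i$ is $C$. The right side of \eqref{eq:tele} is therefore $1$, and $C$ has a low vertex, which belongs to $M$.

For (b), let $d(v)$ and $\nu(v)$ be the numbers of planes of $A$ through $v$ and strictly above $v$, respectively. Form $S$ by omitting each plane of $A$ independently with probability $q$. Taking expectations in \eqref{eq:tele}, with $i=m$, gives
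\begin{equation}\label{eq:gf}
\sum_v\chi(v)(1-q)^{d(v)}q^{\nu(v)}=\Pr[\Pi\cap b_m\ne\emptyset]-\Pr[\Pi\cap b_1\ne\emptyset].
\end{equation}
In a fixed drawing of $P\cap b_i$, a nonempty polygon $\Pi\cap b_i$ has a unique leftmost corner. Hence each probability on the right is also a sum of terms $(1-q)^{d(v)}q^{\nu(v)}$, over the possible leftmost corners, and these have $d(v)\le2$.

Divide \eqref{eq:gf} by $(1-q)^3$ and compare the coefficients of $q^j$, for $j\le W$. For each $d\le2$ there are $O(fW^d)$ terms with $d(v)=d$, and each contributes $O(W^{2-d})$. By acyclicity, no vertex with $d(v)=3$ is high. So only $O(fW^2)$ vertices of $M$ have $\nu(v)=j$. Finally, $\lambda(v)+\nu(v)$ varies by at most $m$ on $M$.
\end{proof}

\subsection{A consequence of the dual Crossing Lemma}

The next lemma will supply the pits. Its proof is Dey's concave-chain argument~\cite{Dey}. For straight lines, Chan~\cite{Chan10} has a related bound with an additional term for local extrema.

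Two vertices of an arrangement of $x$-monotone pseudolines form a \emph{diamond} if each lies strictly between the two pseudolines through the other. The dual Crossing Lemma \cite{TT} (see also \cite[Section~3.2]{SZ}) states that $e>4m$ vertices of an arrangement of $m$ pseudolines span at least $e^3/(64m^2)$ diamonds.

\begin{lemma}\label{lem:dey}
Let $Q$ be a polygon on a plane $b$, and let $H$ be a set of $m$ other planes, none containing a side of $Q$. Let $\mu(X)$ be the number of planes of $H$ below $X$. Call a face of the arrangement induced by $H$ on $b$ \emph{extreme} if it is above all the planes that bound it, or below all of them. If no closed extreme face lies in the interior of $Q$, then $Q$ contains $O(m^{4/3}u^{2/3})$ vertices of this arrangement at which $\mu$ takes one of $u$ given values.
\end{lemma}

\begin{proof}
Draw $Q$ in $\mathbb{R}^2$. In this proof, geometric terms refer to the drawing. Call a pseudoline \emph{red} if its positive side is the upper one, and \emph{blue} otherwise. Let $y_j$ be the number of red--blue vertices in $Q$ with $\mu=j$.

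We first show that $y_j=O(m)$. The edges in $Q$ that separate the values $j$ and $j+1$ form a set $\Gamma_j$ of disjoint simple curves. None is closed, since a closed one would enclose a face where $\mu$ has a local maximum or minimum. So all the curves end on $\partial Q$, and there are at most $m$ of them over all $j$.

Orient them with the larger value on the left. Red edges then run to the right and blue edges to the left. At a red--blue vertex with $\mu=j$, the set $\Gamma_j$ makes a right U-turn and $\Gamma_{j+1}$ makes a left U-turn. On a simple closed curve the numbers of left and right U-turns differ by $2$. Closing a curve of $\Gamma_j$ along $\partial Q$ adds $O(1)$ U-turns. Therefore $\sum_j|y_j-y_{j-1}|=O(m)$, which gives $y_j=O(m)$.

We may assume $u\le m$, so there are $O(mu)=O(m^{4/3}u^{2/3})$ relevant red--blue vertices. By symmetry it remains to count the red--red ones. For such a vertex $p$, let $\lin(p)$ and $\lout(p)$ be the lower of its two pseudolines to the left and to the right of $p$, respectively.

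Fix $j$. Along a pseudoline, the vertices with $\mu=j$ alternately raise and lower $\mu$. A red--red vertex $p$ raises $\mu$ along $\lin(p)$ and lowers it along $\lout(p)$. Join $p$ to the next vertex with $\mu=j$ on $\lout(p)$, if that vertex is in $Q$ and is red--red. This arranges the red--red vertices of value $j$ in at most $m+y_j$ paths with non-overlapping edges. Extend each path by two rays, along $\lin$ of its first vertex and $\lout$ of its last, and call the result a \emph{chain}. A chain is the lower envelope of its pseudolines. The $u$ values give $O(mu)$ chains.

Let $(p,q)$ be a diamond, with $p$ to the left of $q$, and let $C,C'$ be the chains of $p,q$. Then $C$ is above $C'$ at $p$ and below it at $q$. Charge the diamond to $(C,C',z)$, where $z$ is the first common point of the chains to the right of $p$.

No triple is charged twice. Suppose that $(p',q')$ is a second diamond with the same triple. The wedges at the vertices of $C$ before $z$ are disjoint to the right of $z$, and symmetrically for $C'$. Thus $p\ne p'$ and $q\ne q'$; say $p$ precedes $p'$. If $q$ precedes $q'$, then $\lout(p)$ is below $\lout(q)$ at $p$, above it at $p'$, and below it at $q$. If $q'$ precedes $q$, then $\lin(p')$ is below $\lout(q')$ at $p'$, above it at $q'$, and below it at $q$. In both cases two pseudolines cross twice.

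The chains reach $z$ along different pseudolines. If both arrive on bounded edges, then $z$ and the two values of $j$ determine the triple. Suppose that one arrives on a ray, contained in a pseudoline $\ell$. The other chain is then below $\ell$ everywhere on one side of $z$, so the two chains and the ray determine $z$. Altogether there are $O(m^2u^2)$ diamonds, and the dual Crossing Lemma gives the result.
\end{proof}

\section{The upper bound}\label{sec:upper}

As in~\cite{CQW}, we work with bands of consecutive levels. Let $N(n,u)$ be the maximum number of vertices in $u$ consecutive levels of an arrangement of at most $n$ planes. Let $\beta\le 3$ be the smallest number such that
\begin{equation}\label{eq:beta}
N(n,u)=O_\delta\bigl(n^\delta u^3(n/u)^\beta\bigr)\qquad\text{for every $\delta>0$ and all $1\le u\le n$.}
\end{equation}
We assume that $\beta>7/3$ and derive a contradiction. Fix $\gamma>0$ with $7/3+\gamma<\beta$.

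\paragraph{Organization of this section.}
Section~\ref{sub:hier} builds a hierarchy of cells in a nearly extremal arrangement. Section~\ref{sub:classes} introduces the classes and the two operations on them. Section~\ref{sub:final} iterates these operations and then derives the $k$-sensitive bound.

\subsection{The cells of an extremal arrangement}\label{sub:hier}

Let $\delta>0$ be small. By the minimality of $\beta$, there is $\delta'>0$ such that $N(n,u)\ge n^{\delta'}u^3(n/u)^{\beta-\delta}$ for arbitrarily large $n$ and suitable $u\le n$. Since $N(n,u)\le n^3$, these pairs satisfy $n/u\ge n^{\delta'/3}$.

Let $\delta$ tend to $0$, and choose $n$ large enough each time. We obtain a sequence of arrangements, each with a set $U$ of vertices whose levels lie in an interval $[k,k+u)$, such that $R=n/u\to\infty$ and
\begin{equation}\label{eq:ext}
|U|\gtrsim u^3R^\beta,\qquad \log n\lesssim1,\qquad N(n',u')\lesssim u'^3(n'/u')^\beta\quad(1\le u'\le n'\le n).
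\end{equation}
Here and below, $X\lesssim Y$ means $X\le R^{o(1)}Y$ along the sequence, uniformly over the objects concerned. A subset of $U$ is \emph{large} if its size is $\gtrsim|U|$. We will restrict to large subsets, and pass to subsequences, a bounded number of times.

Removing the planes that miss a region shifts all levels in the region by the same amount. Hence, for $w\ge u$,
\begin{equation}\label{eq:mass}
\text{a connected region met by $\lesssim w$ planes contains $\lesssim u^3(w/u)^\beta$ vertices of $U$.}
\end{equation}

\begin{lemma}\label{lem:ball}
Let $c>0$ be fixed and $uR^c\le w\le nR^{-c}$. For all but $o(|U|)$ vertices $v\in U$, the ball of radius $w$ about $v$ is met by $\lesssim w$ planes.
\end{lemma}

\begin{proof}
Let $1\le\kappa\le R^{c/2}$ be a parameter, and take a sample at scale $\kappa w$. By \eqref{eq:ext}, the expected number of its vertices whose level in $\Lambda$ is within $\overline{\kappa w}+u$ of $k$ is $\lesssim(n/\kappa w)^\beta$. Fix a sample of at least four planes that satisfies such a bound and \eqref{eq:net}. These vertices include all vertices of the closed cells that meet $U$. By Lemma~\ref{lem:cover}, $U$ is covered by $\lesssim(n/\kappa w)^\beta$ regions $\Delta_\sigma$ with $|A_\sigma|\lesssim\kappa w$. Each is the interior of a polytope.

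Fix one region $\Delta=\Delta_\sigma$. Call $v\in U\cap\Delta$ \emph{exposed} if its ball contains a point $Y\notin\Delta$. We claim that there are $\lesssim\kappa^2u^3(w/u)^\beta$ exposed vertices. By \eqref{eq:mass} we may assume that $|A_\sigma|\ge w\log n$.

Take a sample $H$ of $A_\sigma$ at scale $w$. With probability $1-o(1)$, we have $4\le|H|\lesssim\kappa$ and \eqref{eq:net} holds in $\A(A_\sigma)$. Lemmas~\ref{lem:zone} and~\ref{lem:cover} then cover the cells of $\A(H)$ that meet $\partial\Delta$ by $\lesssim\kappa^2$ regions, each met by $\lesssim w$ planes of $A_\sigma$. By \eqref{eq:mass}, these cells contain $\lesssim\kappa^2u^3(w/u)^\beta$ vertices of $U\cap\Delta$. On the other hand, an exposed vertex shares an open cell of $\A(H)$ with its point $Y$ with probability at least $(1-1/w)^{w+3}\ge1/4$, and that cell meets $\partial \Delta$. The claim follows.

In total there are $\lesssim\kappa^{2-\beta}|U|$ exposed vertices, uniformly in $\kappa$. This is $o(|U|)$ for a suitable $\kappa=R^{o(1)}$. The ball about any other vertex lies in one of the regions.
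\end{proof}

For each $v\in U$ choose one of its three planes, and call it $b(v)$. Given nested samples $S_0\subseteq S_1\subseteq\cdots$, none containing a plane through $v$, let $P_l(v)$ be the closed cell of $\A(S_l)$ that contains $v$. We call $l$ the \emph{stage}, and the pair $(b(v),P_l(v))$ the \emph{stage-$l$ incidence} of $v$.

\begin{lemma}\label{lem:hier}
For every fixed $L\ge2$ there are a fixed positive power $K$ of $R$, scales $w_l=w_0K^{-l}\ge u$, nested samples $S_l$, and numbers $I_l$, for $0\le l\le L$, and a large set $U^*\subseteq U$, such that the following hold for all $v\in U^*$ and all indices in range.
\begin{enumerate}
\item[(a)] The vertex $v$ lies on no sampled plane. The cell $P_l(v)$ has $\lesssim1$ vertices and diameter at most $\overline{w_l}$, and its interior contains the ball of radius $2\overline{w_{l+1}}$ about $v$. It is cut by $\lesssim w_l$ planes, of which $\lesssim K^{i}$ belong to $S_{l+i}$.
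\item[(b)] There are $\lesssim(n/w_l)^\beta$ distinct cells $P_l(v)$.
\item[(c)] There are $\lesssim I_l$ stage-$l$ incidences, and each belongs to $\lesssim|U|/I_l$ vertices of $U^*$.
\item[(d)] $I_{l+1}\ge K^{4/3+\gamma}I_l$.
\item[(e)] The interior of the polygon $b(v)\cap P_l(v)$ contains at least $K^{4/3+\gamma/2}w_{l+1}^2$ vertices whose level is within $\overline{w_{l+1}}+u$ of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a longer sequence of scales. Let $T=L^g$ for a large constant $g$. Put $K_0=R^{1/(T+2)}$ and $w_t=nK_0^{-t-1}$ for $0\le t\le T$, and take nested random samples $S_t$ at these scales. With probability $1-o(1)$ they all satisfy \eqref{eq:net} and have at least four planes.

By Lemma~\ref{lem:ball}, for all but $o(|U|)$ vertices $v$ and for every $t$, the ball of radius $2\overline{w_t}$ about $v$ is met by $\lesssim w_t$ planes. This ball contains $P_t(v)$. In expectation, $\lesssim w_t/w_{t'}$ of its planes belong to $S_{t'}$. Markov's inequality, for $t'\ge t$ and for $t'=t-1$, shows that $v$ satisfies (a), with $K_0$ for $K$, with probability $1-o(1)$. Property (b) holds with probability $1-o(1)$, by the count at the start of the proof of Lemma~\ref{lem:ball}.

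For $t<t'$, let $\varphi_{t,t'}(v)$ be the number of vertices interior to the polygon $Q=b(v)\cap P_t(v)$ whose level is within $\overline{w_{t'}}+u$ of $k$. Consider a stage-$t'$ subcell of $P_t(v)$ that meets both $b(v)$ and $U$. It has a corner on $b(v)$. This corner is on $\partial Q$, or it is one of these vertices with its two other planes in $S_{t'}\setminus S_t$. Condition on $S_t$ and apply Markov's inequality. With probability $1-o(1)$, the number of such subcells is
\begin{equation}\label{eq:children}
\lesssim w_t/w_{t'}+\varphi_{t,t'}(v)/w_{t'}^2 .
\end{equation}
Fix samples for which half of the vertices have all these properties.

Among these vertices, count those that share the stage-$t$ incidence of $v$, and round the count to a power of two. On a large subset the result is a number $m_t$ independent of $v$, for every $t$. This gives (c), with $I_t=|U|/m_t$.

We have $I_0\lesssim nK_0^3$ and $I_{t+1}\lesssim K_0^3I_t$. Also $m_T\lesssim w_T^2=u^2K_0^2$, so that $I_T\gtrsim nR^{\beta-1}K_0^{-2}$. Hence the function $t\mapsto\log_{K_0}I_t$ has increments at most $3+o(1)$ and average slope at least $\beta-1-5/T$. Fix $\alpha$ with $4/3+\gamma<\alpha<\beta-1$. For large $g$ the average slope exceeds $\alpha$.

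Divide $[0,T]$ into $L$ equal intervals. If one has average slope below $4/3+\gamma$, another has average slope exceeding that of the whole by at least $(\alpha-4/3-\gamma)/L$. Pass to that interval and repeat. The slopes are bounded, so for large $g$ this stops within $g-1$ rounds. The $L+1$ division points of the last interval, renumbered $0,\dots,L$, satisfy (a)--(d).

Finally, by \eqref{eq:children}, an incidence that violates (e) gives rise to $\lesssim K^{4/3+\gamma/2}$ incidences at the next stage. By (c) and (d), all such incidences together account for $\lesssim K^{-\gamma/2}|U|$ vertices. We discard these vertices.
\end{proof}

By (a), a cell $P_l(v)$ has $\lesssim K^{3i}$ subcells at stage $l+i$. An unsampled plane meets $\lesssim K^{2i}$ of them, and the line of two unsampled planes meets $\lesssim K^i$ of them.

\begin{lemma}\label{lem:pit}
Let $v\in U^*$, $b=b(v)$ and $l\le L-4$. Take a new sample $S$ of $\Lambda\setminus\{b\}$ at scale $w_{l+4}$. With probability $1-o(1)$, some closed cell of $\A(S\cup\{b\})$ in the interior of $P_l(v)$ is a pit under $b$ or a hill over $b$.
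\end{lemma}

\begin{proof}
Let $Q=b\cap P_{l+1}(v)$, and let $H$ consist of the planes of $S$ that cut $P_{l+1}(v)$. Consider the vertices in $Q$ provided by Lemma~\ref{lem:hier}(e) at stage $l+1$. The expected number of them whose two other planes are in $H$ is at least $K^{16/3+\gamma/2}$. The variance is $\lesssim K^3$ times the expectation, since each plane other than $b$ contains $\lesssim w_{l+1}$ of these vertices. So, with probability $1-o(1)$, at least half the expected number occur.

By Chernoff's bound, with probability $1-o(1)$ we also have $|H|\lesssim K^3$, and at every vertex in $Q$ the number of planes of $H$ below it deviates from its expectation by $\lesssim K^{3/2}$. On our vertices the expectation varies by $\lesssim w_{l+2}/w_{l+4}=K^2$. If the hypothesis of Lemma~\ref{lem:dey} held, only $\lesssim(K^3)^{4/3}(K^2)^{2/3}=K^{16/3}$ of them could occur. Hence there is an extreme face $F$ in the interior of $Q$, and it is a face of $\A(S\cup\{b\})$. By symmetry, assume that $F$ is above its bounding planes.

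Let $C$ be the cell just below $F$. Suppose that $C$ has a facet on a plane $a\ne b$ and lies below $a$. Eliminate $b$ between a relatively interior point of that facet and a point above all the planes. The result is a point of $b$ that is above the bounding planes of $F$, hence in $F$, and also above $a$. This is impossible, so $C$ is a pit.

If $S$ satisfies \eqref{eq:net}, then $C$ lies within distance $\overline{w_{l+1}}+\overline{w_{l+4}}$ of $v$. By Lemma~\ref{lem:hier}(a), it is then in the interior of $P_l(v)$.
\end{proof}

\subsection{Partitioning the pseudoplanes of a cell}\label{sub:classes}

Fix an integer $h\ge15/\gamma$ and put $r=K^h$. Fix an integer $J\ge20$ so large that
\begin{equation}\label{eq:J}
3\gamma(J-19)\ge20\qquad\text{and}\qquad \theta:=2+\gamma+\frac{J+1}{3(J-19)}<\beta .
\end{equation}
The constant $L$ will be chosen last.

\begin{definition}
A \emph{system} at stage $l$ consists of a large set $U'\subseteq U^*$ and a partition of its stage-$l$ incidences into \emph{classes}, such that the incidences of a class have a common cell. We regard a class as a set of planes attached to that cell. Let $E$ and $V$ be the numbers of ordered pairs and ordered triples, respectively, of distinct planes of a class that have a common point in its cell, summed over all classes.

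The system has \emph{type} $(Z,\pi,\eta)$ if, with $s=I_l/Z$, there are $\lesssim Z$ classes, each class has at most $\max\{1,s\}$ planes, and
\[
E\lesssim\pi I_ls=\pi I_l^2/Z,\qquad V\lesssim\eta I_ls^2=\eta I_l^3/Z^2 .
\]
\end{definition}

The condition on the sizes can always be met by splitting the big classes. This adds $\lesssim Z$ classes and increases neither $E$ nor $V$, and we will do it without comment. By \eqref{eq:mass}, a large set occupies $\gtrsim(n/w_l)^\beta$ cells at stage $l$. Therefore
\begin{equation}\label{eq:Zlower}
Z\gtrsim(n/w_0)^\beta K^{\beta l}.
\end{equation}

A system \emph{induces} one at stage $l+i$. A class $B$ and a subcell $p$ of its cell give the class $B_p$ of those $b\in B$ for which $(b,p)$ is an incidence of $U'$. This multiplies the number of classes by $\lesssim K^{3i}$ and $E$ by $\lesssim K^i$. It does not increase $V$, because three planes have at most one common point in a cell.

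\begin{lemma}\label{lem:start}
There are constants $l_0$ and $c$, independent of $L$, such that for $L\ge l_0$ there is a system at stage $l_0$ of type $\bigl((n/w_0)^\beta K^c,\,1,\,r^{-2J}\bigr)$.
\end{lemma}

\begin{proof}
Put $\rho=K^{l_0}$. A stage-$0$ cell contains $\lesssim\rho^3$ vertices of $\A(S_{l_0})$. Group the planes of its incidences by their signs at these vertices. The dual of a set system of VC-dimension at most $4$ has VC-dimension at most $31$~\cite{As}. By the Sauer--Shelah lemma there are thus $\lesssim\rho^{93}$ groups. This gives a system at stage $0$ of type $(Z,1,1)$, where $Z=(n/w_0)^\beta\rho^{93}$.

All the planes of a class cut the same $\lesssim\rho^2$ subcells at stage $l_0$. Since $I_{l_0}\ge\rho^{4/3+\gamma}I_0$, the induced system has type $(Z\rho^2,1,\rho^{-3\gamma})$. Take $l_0=\lceil 2Jh/(3\gamma)\rceil$ and $c=95l_0$.
\end{proof}

In a system at stage $l$, let $\deg(v)$ be the number of planes $b'\ne b(v)$ in the class of $v$ such that the line $b(v)\cap b'$ meets the smaller cell $P_{l+1}(v)$. Call the system \emph{sparse} if $\deg(v)\le sr^{-8}$ for at least half of the vertices $v\in U'$, and \emph{dense} otherwise.

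The degree depends only on the stage-$(l+1)$ incidence of $v$, and its sum over these incidences is $\lesssim KE$. Its average over $U'$ is therefore $\lesssim KE/I_{l+1}\lesssim\pi s$. In particular,
\begin{equation}\label{eq:sparse}
\text{a system with $\pi\le r^{-9}$ is sparse.}
\end{equation}

\begin{lemma}\label{lem:sparse}
A sparse system of type $(Z,\pi,\eta)$ at stage $l\le L-5h-4$ yields a system of type $(Zr^{2+\gamma},\,\pi r^{1/3},\,\eta r^{-\gamma})$ at stage $l+h$.
\end{lemma}

\begin{proof}
Keep only the vertices with $\deg(v)\le sr^{-8}$. The induced system at stage $l+1$ has $\lesssim ZK^3$ classes. In each of them, every plane meets at most $sr^{-8}$ others inside the cell.

In the induced system at stage $l+h$, discard the classes with fewer than $sr^{-4}$ planes. They contain $\lesssim Zr^3\cdot sr^{-4}=I_l/r$ incidences, so a large set remains. We claim that a class $B$ at stage $l+1$, with cell $P$, gives rise to $\lesssim r^2K^{12}$ remaining classes $B_p$.

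There are at most $r^3$ subcells $p$, and $r^3\cdot sr^{-8}<sr^{-4}$. We can therefore greedily choose a plane $b_p$ in each remaining $B_p$ so that no two distinct chosen planes meet in $P$. Assign to each chosen plane a vertex $X^+$ of $P$ above it and a vertex $X^-$ below it. This divides the chosen planes into $\lesssim1$ groups.

Each group can be ordered as a stack. Indeed, for $b,b'$ in one group, $b\cap P$ lies strictly on one side of $b'$. Suppose that it lies below. A point of $P$ below $b$ and on or above $b'$ would give, by elimination with $X^+$, a point of $b\cap P$ above $b'$. So every point of $P$ on or below $b$ is strictly below $b'$. In the other case, $X^-$ gives the same conclusion with $b$ and $b'$ exchanged.

Fix one stack. For a subcell $p$ whose plane $b_p$ is in this stack, apply Lemma~\ref{lem:pit} to a vertex with incidence $(b_p,p)$. One of the two outcomes has probability at least $1/2-o(1)$. By symmetry it suffices to count the subcells for which this is the pit. The first plane of the stack meets $\lesssim r^2$ subcells, and we set those aside.

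Put $w=w_{l+h}$. The sample in Lemma~\ref{lem:pit} has scale $wK^{-4}\ge r^4$, so it avoids the stack with probability $1-o(1)$. By Lemma~\ref{lem:lovasz}(a), with probability at least $1/3$ it contains the three planes of some vertex of $M$ in the interior of $p$. Hence the interior of $p$ contains at least $(wK^{-4})^3/3$ vertices of $M$.

The levels of all these vertices are within $\overline w+u$ of $k$. By Lemma~\ref{lem:lovasz}(b), their total number is $\lesssim(rw)^2w$. So there are $\lesssim r^2K^{12}$ such subcells, and the claim follows.

We are left with $\lesssim Zr^2K^{15}\le Zr^{2+\gamma}$ classes. The bound on $E$ has been multiplied by $\lesssim r$, the bound on $V$ is unchanged, and $I_{l+h}\ge r^{4/3+\gamma}I_l$. We may thus multiply $\pi$ and $\eta$, respectively, by
\[
r^{\,1+(2+\gamma)-2(4/3+\gamma)}\le r^{1/3}\qquad\text{and}\qquad r^{\,2(2+\gamma)-3(4/3+\gamma)}=r^{-\gamma}.\qedhere
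\]
\end{proof}

\begin{lemma}\label{lem:dense}
A dense system of type $(Z,\pi,r^{-2J})$ at stage $l<L$ yields a system of type $(Zr^{J+1},\,r^{10-J},\,r^{20-2J})$ at stage $l+1$.
\end{lemma}

\begin{proof}
Keep only the vertices with $\deg(v)>sr^{-8}$, but leave the classes as they are. Let $b$ belong to a class $B$ with cell $P$. The other planes of $B$ that meet the polygon $Q=b\cap P$ cut \emph{chords} in it. The stage-$(l+1)$ subcells divide $Q$ into $\lesssim K^2$ \emph{tiles}. The \emph{weight} of a tile $b\cap p$ is the number of remaining vertices with incidence $(b,p)$. A tile of positive weight is met by more than $sr^{-8}$ chords. Let $\omega$ be the total weight in $Q$.

Discard $(b,P)$ if more than $Ks^2r^{-2J}$ pairs of its chords cross. By the bound on $V$, this affects $\lesssim I_l/K$ incidences. Discard it also if $\omega<K^{-1/6}|U|/I_l$. A large set of vertices remains. For the remaining incidences, the tiles met by any one chord have total weight
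\begin{equation}\label{eq:light}
\lesssim K|U|/I_{l+1}\le K^{-1/6}\omega .
\end{equation}

\emph{Step 1: four regions on each plane.} Fix a remaining incidence $(b,P)$. For each tile of positive weight, choose one of the chords that meet it, uniformly and independently. The expected number of crossing pairs of chosen chords is
\[
\lesssim Ks^2r^{-2J}\bigl(K^2r^8/s\bigr)^2=K^5r^{16-2J}.
\]
Call a chord \emph{exceptional} if it crosses a chosen chord. The expected number of exceptional chords is $\lesssim K^3sr^{8-2J}$. Fix a choice in which distinct chosen chords are disjoint and at most $\frac12sr^{9-2J}$ chords are exceptional.

Every chord joins two different sides of $Q$, and $Q$ has $\lesssim1$ sides. So there are two sides such that the tiles whose chosen chords join them have total weight $\omega'\gtrsim\omega$. These chords are disjoint, hence linearly ordered. By \eqref{eq:light}, three of them divide $Q$ into consecutive regions $Q_0,Q_1,Q_2,Q_3$, each containing tiles of total weight at least $\omega'/5$ that avoid the three chords. From now on we consider only these tiles.

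Let $X$ be a corner of a tile in $Q_0$, and let $X'$ be a corner of a tile in $Q_2$. A non-exceptional chord that meets a tile in $Q_1$ stays in the quadrilateral $Q_1$. It must then join the same two sides of $Q$, so it separates $X$ from $X'$. A non-exceptional chord that meets a tile in $Q_3$ stays in $Q_3$, so it does not separate $X$ from $X'$.

\emph{Step 2: two linear orders.} The points $X,X'$ are the crossings of $b$ with two edges $e,e'$ of $\A(S_{l+1})$ in $P$. Orient these edges so that they cross $b$ upwards, and call the pair of oriented edges the \emph{frame} of $b$. There are $\lesssim K^6$ possible frames in $P$. The planes of $B$ with a given frame are linearly ordered along $e$ and along $e'$. For two of them, $b$ and $b'$, the plane $b'$ separates the points $X,X'$ of $b$ if and only if the pair is inverted.

Apply Lemma~\ref{lem:ES}, with $j=r^J$, to the planes of each frame. If $b$ falls in an increasing part, keep the vertices of its tiles in $Q_1$. Otherwise keep those of its tiles in $Q_3$. A large set remains. The parts induce a system at stage $l+1$ with $\lesssim ZK^6r^JK^3\le Zr^{J+1}$ classes.

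Suppose that $b$ meets another plane $b'$ of its new class inside the new cell. By Step~1, the chord of $b'$ on $b$ is exceptional, or the pair is inverted in an increasing part, or it is non-inverted in a decreasing part. For a given $b$ there are thus at most $D=sr^{9-2J}$ such planes $b'$. Hence the new system has $E\lesssim I_{l+1}D$ and $V\lesssim I_{l+1}D^2$. The new value of $s$ is $s'=I_{l+1}/(Zr^{J+1})\ge sr^{-J-1}$, so $D\le r^{10-J}s'$, as required.
\end{proof}

\subsection{The complexity of the \texorpdfstring{$k$}{k}-level}\label{sub:final}

\begin{lemma}\label{lem:global}
For every $\eps>0$ and all $n,u\ge1$, we have $N(n,u)=O(n^{7/3+\eps}u^{2/3})$.
\end{lemma}

\begin{proof}
The case $u>n$ is trivial, so by \eqref{eq:beta} it suffices to refute the assumption $\beta>7/3$. Start with the system of Lemma~\ref{lem:start}. Apply Lemma~\ref{lem:sparse} whenever the current system is sparse, and Lemma~\ref{lem:dense} whenever it is dense.

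After a dense step we have $\pi=r^{10-J}$. By \eqref{eq:sparse}, the next $3(J-19)$ steps are sparse. By \eqref{eq:J}, they bring $\eta$ from $r^{20-2J}$ back to at most $r^{-2J}$. Sparse steps never increase $\eta$, so the hypothesis of Lemma~\ref{lem:dense} holds whenever it is needed.

Stop after $m$ sparse steps. At most $1+m/(3(J-19))$ dense steps have occurred, so
\[
Z\le(n/w_0)^\beta K^c\,r^{\,J+1+\theta m}.
\]
The stage is at least $mh$, and \eqref{eq:Zlower} gives $Z\gtrsim(n/w_0)^\beta r^{\beta m}$. These bounds are contradictory if $(\beta-\theta)m>c+J+1$. Such an $m$ can be chosen independently of $L$. Taking $L=l_0+m(h+1)+5h+4$ then makes all the steps available.
\end{proof}

The dependence on $k$ now follows by the sampling method of \cite{AACS,CS}, with Lemma~\ref{lem:cover} in place of a decomposition into prisms.

\begin{theorem}\label{thm:main}
Let $\eps>0$ and $k\ge1$. In an arrangement of $n$ pseudoplanes in general position that satisfy \textup{(i)--(iii)}, the complexity of the $k$-level is $O(nk^{4/3+\eps})$. More generally, for $1\le u\le k$, the levels $k-u+1,\dots,k$ together contain $O(nk^{4/3+\eps}u^{2/3})$ vertices. The constants depend only on $\eps$.

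The same bounds hold for the cocircuits of an acyclic uniform oriented matroid of rank four on $n$ elements, where the level of a cocircuit is its number of positive entries.
\end{theorem}

\begin{proof}
By Section~\ref{sec:prelim} it suffices to treat arrangements in $S^3$. Put $a=7/3+\eps$. If $n=O(k)$, apply Lemma~\ref{lem:global}. Otherwise sample the planes with probability $p=1/(2k)$, and let $P$ be the closed cell below all the sampled planes. For a vertex of level at most $k$, the probability that it lies in $P$ and that at least four planes are sampled is at least $1/4$.

Apply Lemma~\ref{lem:cover} to $P$, with $o$ below all the planes. Then $\dist(o,v)=\lambda(v)+3$ for every vertex $v$. Apply Lemma~\ref{lem:global} to each set $A_\sigma$. The number of vertices of the given levels in $P$ is at most a constant times $u^{2/3}\sum_v(\lambda(v)+3)^a$, where $v$ ranges over the vertices of $P$. The expectation of this sum is
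\[
\sum_{v}p^3(1-p)^{\lambda(v)}(\lambda(v)+3)^a
=O(k^a)\sum_v(p/2)^3(1-p/2)^{\lambda(v)},
\]
where $v$ now ranges over all vertices of the arrangement. The last sum is the expected number of vertices of the bottom cell of a sample with probability $p/2$, which is $O(np)$. The theorem follows.
\end{proof}

\section{A lower bound}\label{sec:lower}

For planes it is well known that planar constructions can be lifted to space with a gain of a factor $n$; see \cite{Ed,Toth}. We check that the same can be done with pseudolines while keeping condition~(iv).

\begin{proposition}\label{prop:lower}
If a simple arrangement of $m$ pseudolines has $H$ vertices at level $j$, then some family of $3m$ pseudoplanes satisfying \textup{(i)--(iv)} has at least $2mH$ vertices at level $j+m-1$.
\end{proposition}

\begin{proof}
Call a piecewise linear function \emph{simple} if it has exactly one zero, changes sign there, and has nonzero slopes near this zero and at both ends. This property survives adding a piecewise linear function with small slopes and a small value at $0$. Represent the pseudolines by functions $f_1,\dots,f_m$ with simple pairwise differences. Take the surfaces
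\[
F_i:\ z=f_i(x)+t_iy\quad(1\le i\le m),\qquad
G_c:\ z=M\mu_c(y-c+\theta_cx)\quad(1\le c\le 2m).
\]
The $\mu_c$ are generic, positive for odd $c$ and negative for even $c$. The $\theta_c$ are small and generic. We then choose $M$ large, and finally $0<t_1\ll\dots\ll t_m\ll1$.

All the surfaces are affine in $y$, with distinct coefficients. So each intersection curve projects to the graph of a piecewise linear function of $x$. Conditions (iii) and (iv) hold if all differences of these functions are simple. The three differences within a triple of surfaces are proportional, so one check per triple suffices.

For $i<i'$, the function of $F_i\cap F_{i'}$ is $(f_i-f_{i'})/(t_{i'}-t_i)$. Compared with it, the function of any curve on some $G_c$, or on some $F_{i''}$ with $i''>i'$, is a small perturbation. This settles all pairs of curves of which one lies on two of the $F_i$, and all triples with at least two of the $F_i$. In the remaining cases, the two functions tend to linear functions with distinct slopes as $M\to\infty$. Small generic vertical translations ensure general position.

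Each of the $H$ planar vertices gives a vertex on each $G_c$, with $y$ close to $c$ and $x,z$ bounded. Exactly $j$ of the $F_i$ pass below it. A plane $G_{c'}$ passes below it if and only if $c'$ is odd and larger than $c$, or even and smaller than $c$. There are $m-1$ such planes.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:main}, Proposition~\ref{prop:lower} and the construction of Holmsen and Lee~\cite{HL} place the maximum complexity of a level of $n$ pseudoplanes between
\[
\Omega\bigl(n^{1+\log26/\log13}\bigr)=\Omega(n^{2.2702})\qquad\text{and}\qquad O(n^{7/3+\eps}),
\]
with or without condition (iv). The gap between these exponents is exactly the gap that remains for pseudolines. We have not determined the true exponent. It is $7/3$ if Dey's exponent is tight for pseudolines, and it would be interesting to know whether it exceeds the planar exponent by exactly one in any case.

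We have also not removed the $\eps$. Because the proof argues by contradiction along a sequence of examples, it gives no explicit dependence of the constant on $\eps$. Is the complexity of the $k$-level $O(nk^{4/3})$? Finally, the natural analogue of our bound for pseudohyperplanes in $\mathbb{R}^d$ is $O(n^{d-2/3+\eps})$, which we leave open for $d\ge4$.

\end{document}
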